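\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Higher direct images under proper morphisms]{Higher direct images of
log canonical divisors and positivity theorems for proper analytic morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\red}{\mathrm{red}}
\newcommand{\xdiv}{\operatorname{div}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
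\newtheorem{say}[thm]{}
\newtheorem{ex}{Example}[section]
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1} (#2).\ }

\begin{document}

\begin{abstract}
We remove projectivity from the canonical extension theorem and the
semi-positivity theorem for $R^if_*\omega_{X/Y}(D)$, without assuming that
$f$ is K\"ahler. For complex spaces, the first theorem holds at a point if the
fiber over that point is in Fujiki's class $\mathcal C$, and the second holds
on a compact curve if the inverse image of that curve is in $\mathcal C$.
Neither condition can be omitted. For rigid analytic spaces of characteristic
zero, properness of $f$ suffices for both. We extend Kawamata's positivity
theorem in the same way. As an application, the canonical ring of every smooth
proper rigid analytic space of characteristic zero is finitely generated.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

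This paper asks how much of the positivity theory of log canonical divisors
depends on a polarization.

Let $f:X\to Y$ be a projective morphism of smooth complex varieties, and let
$D$ be a simple normal crossing divisor on $X$. Suppose that all strata of
$(X,D)$ dominate $Y$ and are smooth outside a simple normal crossing divisor
on $Y$. Fujino proved that $R^if_*\omega_{X/Y}(D)$ is the upper canonical
extension of the bottom Hodge filtration, and that it is semi-positive when
the local monodromies are unipotent
\cite[Theorems 3.1.3, 3.1.6, 3.2.5]{f1}. The case $D=0$ is due to Fujita,
Kawamata, Koll\'ar and Nakayama \cite{fujita,ka1,ko2,n}.

These theorems were extended to simple normal crossing pairs in
\cite{ff1,ffs}. Building on Takegoshi's work \cite{tak}, Fujino and Fujisawa
proved them for proper morphisms of complex spaces such that every stratum of
$(X,D)$ is a K\"ahler manifold \cite[Theorems 1.1, 1.3]{ff2}. Fujino and
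Takayama treat twisted direct images under weakly semi-stable locally K\"ahler
morphisms \cite{ft}. In all these results the whole family is polarized, at
least locally on $Y$.

We show that only the part of $X$ lying over the point or the curve in
question matters. The nearby fibers need not be bimeromorphic to K\"ahler
spaces. Over a non-archimedean field no substitute for projectivity is needed
at all.

\subsection{Main Results}

The ground field $K$ is either $\bC$ or an algebraically closed field of
characteristic zero, complete for a non-trivial non-archimedean absolute value.
The residue characteristic is arbitrary. A \emph{space} is a separated complex
or rigid analytic space, a \emph{manifold} is a smooth space, and
\emph{compact} means proper over $K$.

\begin{defn}
A complex space is \emph{good} if it is compact and its reduction is in
Fujiki's class $\mathcal C$. A rigid space is \emph{good} if it is compact.
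\end{defn}

\begin{say}\label{setting}
Let $(X,D)$ be a simple normal crossing pair, $f:X\to Y$ a proper morphism to a
connected manifold, and $\Sigma$ a simple normal crossing divisor on $Y$.
Assume that every stratum of $(X,D)$ dominates $Y$ and is smooth over
$Y_0:=Y\setminus\Sigma$. Put $d:=\dim X-\dim Y$.

Let $\cV^j$ be the lower canonical extension of the $j$-th de Rham cohomology
with compact support of $X\setminus D$ over $Y_0$. Over $\bC$ it extends
$R^j(f|_{X\setminus D})_!\bC\otimes\cO_{Y_0}$; the general construction is in
Lemma \ref{extension}. If $K=\bC$ and $X$ is smooth, then $(\cV^{d-i})^*$ is
the upper canonical extension of
$R^{d+i}(f|_{X\setminus D})_*\bC\otimes\cO_{Y_0}$. We call $\cV^j$
\emph{unipotent} if its residues are nilpotent. Over $\bC$ this means that the
local monodromies are unipotent.
\end{say}

\begin{say}
The two main theorems are proved in Section \ref{sec3}.

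\begin{main}[Canonical extension]\label{A}
In the setting of \ref{setting}, let $y\in Y$ be a point such that $f^{-1}(y)$
is good. Then, near $y$, every $R^jf_*\cO_X(-D)$ is locally free, and the
natural map from de Rham cohomology extends to a surjection
$\cV^j\to R^jf_*\cO_X(-D)$. Dually, $R^if_*\omega_{X/Y}(D)$ is the subbundle of
$(\cV^{d-i})^*$ which extends the bottom Hodge filtration $F^d$.
\end{main}

\begin{main}[Semi-positivity]\label{B}
In the setting of \ref{setting}, assume that $\cV^{d-i}$ is unipotent. Let
$\nu:V\to Y$ be a morphism from a projective variety such that $X\times_YV$ is
good. Then $\nu^*R^if_*\omega_{X/Y}(D)$ is a semi-positive (that is, nef)
vector bundle.
\end{main}

For rigid spaces the goodness assumptions are automatic. For complex spaces
they hold if $f$ is projective or if the strata are K\"ahler. They are strictly
weaker than these conditions, and they cannot be omitted (Section \ref{sec5}).
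We treat only the bottom step of the Hodge filtration, and make no claim about
the other steps.

The proofs use neither the nilpotent orbit theorem nor curvature, since the
family need not carry a polarized variation of Hodge structure. They use Hodge
theory only on compact spaces. In Section \ref{sec2} we turn it into a
surjectivity statement on infinitesimal neighborhoods of a compact divisor, and
derive the torsion-freeness that we need. Theorem \ref{A} then follows by
testing on a single arc through $y$. The same test embeds the fibers of
$R^jf_*\cO_X(-D)$ into the cohomology of the reduced fibers of a model of $f$,
which leads to Theorem \ref{B}.
\end{say}

\begin{say}
In Section \ref{sec4} we extend the positivity theorem of Kawamata \cite{ka2}
and Fujino \cite[Theorem 4.1.1]{f1}: the moduli part of a proper lc-trivial
fibration has non-negative degree on every compact curve with good inverse
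image (Theorem \ref{kpt}). For the K\"ahler case see \cite[Section 21]{f3}. For
projective fibrations with generically effective boundary the moduli part is
even b-semi-ample \cite{bfmt}; we do not address semi-ampleness. The method of
Fujino and Mori \cite{fm} then gives the following.

\begin{main}\label{C}
Let $X$ be a connected smooth proper rigid analytic space over $K$, and let
$\Delta$ be a $\bQ$-divisor with simple normal crossing support and
coefficients in $[0,1)$. Then
$\bigoplus_{m\geq0}H^0(X,\omega_X^m(\fl{m\Delta}))$ is a finitely generated
$K$-algebra.
\end{main}

The complex analogue is true for compact K\"ahler manifolds and false for
general compact complex manifolds; see \cite{f2,wilson}.
\end{say}

\subsection{Preliminaries}

\begin{defn}
A pair $(X,D)$, with $X$ of pure dimension, is a \emph{simple normal crossing
pair} if the irreducible components of $X$ and $D$ are smooth and, near each
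point, $X=\{x_1\cdots x_r=0\}$ in a polydisc and
$D=X\cap\{x_{r+1}\cdots x_s=0\}$. A \emph{stratum} is an irreducible component
of an intersection of some irreducible components of $X$ and $D$.
\end{defn}

\begin{say}[Conventions]
Points are $K$-points. We freely shrink $Y$ to a relatively compact
(quasi-compact, in the rigid case) neighborhood of a given compact subspace.
Closed subspaces of good spaces, and spaces projective over good spaces, are
good \cite[\S1.1]{fujiki}. We use resolution and principalization by
blow-ups, functorial for smooth morphisms \cite{temkin}.

For $f:X\to Y$ as in \ref{setting}, relative duality reads
\begin{equation}\label{duality}
Rf_*\omega_{X/Y}(D)[d]\simeq R\mathcal Hom(Rf_*\cO_X(-D),\cO_Y).
\end{equation}
For complex spaces see \cite{rrv}. For rigid spaces it follows from
Grothendieck duality for the truncations of a formal model of $f$, by passing
to the limit and then to the generic fiber; see \cite[Section 2]{zav} for the
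dualizing complexes involved.
\end{say}

\section{Surjectivity and torsion-freeness}\label{sec2}

\subsection{Complexes of manifolds}

We replace a pair by the system of its strata. This allows us to blow up
without keeping track of log canonical centers.

\begin{defn}
A \emph{complex} $f:X_\bullet\to Y$ consists of finitely many manifolds
$X_0,X_1,\dots$, proper over $Y$, and operators $\partial:X_n\to X_{n-1}$ with
$\partial^2=0$. On each connected component of $X_n$, the operator $\partial$
is a formal $\mathbb Z$-linear combination of $Y$-morphisms, called \emph{face
maps}. The $X_n$ need not be equidimensional.

A sheaf $\cF$ on $X_\bullet$ is a family of sheaves on the $X_n$ with pull-back
maps along face maps, such that the pull-back along a composite depends only on
the composite morphism. Totalizing functorial flasque resolutions defines
$Rf_*\cF$ and $H^j(X_\bullet,\cF)$, and likewise for complexes of sheaves. A
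divisor on $X_\bullet$ is a divisor on every $X_n$. Properties such as ``smooth''
or ``good'' are required for every $n$. We usually omit the index $n$.
\end{defn}

The following is our only Hodge-theoretic input.

\begin{prop}\label{hodge}
If $V_\bullet$ is a complex of good manifolds, then
$H^j(V_\bullet,\Omega^\bullet)\to H^j(V_\bullet,\cO)$ is surjective for every
$j$.
\end{prop}

\begin{proof}
Manifolds in class $\mathcal C$ have the Hodge decomposition. Hence, for
$K=\bC$, the total complex $R\Gamma(V_\bullet,\Omega^\bullet)$ underlies a
mixed Hodge complex, and the spectral sequence of its Hodge filtration
degenerates at $E_1$ \cite[8.1.9, 8.1.15]{d2}. The rigid case is proved in
Section \ref{sec6}.
\end{proof}

For an effective divisor $E$ with simple normal crossing support on a manifold,
put
$$
\Omega^\bullet[E]:=\Omega^\bullet(\log E_\red)(-E)\subset\Omega^\bullet .
$$
These subcomplexes decrease as $E$ increases, and they are compatible with
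pull-back. Moreover,
\begin{equation}\label{qis}
\Omega^\bullet[E]\subset\Omega^\bullet[E_\red]
\quad\text{is a quasi-isomorphism.}
\end{equation}
Indeed, let $E_1=\{x_1=0\}$ have multiplicity $e>0$ in $E$. On
$\Omega^\bullet[E]/\Omega^\bullet[E+E_1]$, contraction with $x_1\partial_{x_1}$
is a homotopy between zero and multiplication by $e$.

Let $T$ be a simple normal crossing divisor on a manifold, and let $Z,B\leq T$
be reduced divisors. Put $\Gamma_q:=\coprod S_0$, the union over all chains
$S_0\subsetneq\dots\subsetneq S_q$ of strata of $T$ with $S_q\subset Z$ and
$S_q\not\subset B$. The alternating sum of the maps omitting one member of a
chain makes $\Gamma_\bullet$ a complex; chains contained in $B$ count as zero.

\begin{lem}\label{strata}
For every $p$, the complex $\Omega^p_{\Gamma_0}\to\Omega^p_{\Gamma_1}\to\cdots$
is a resolution of $\Omega^p[B]/\Omega^p[B\cup Z]$.
\end{lem}

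\begin{proof}
We compute stalks. Let $T=\{\prod_{k\in I}x_k=0\}$, and let $I_Z,I_B\subset I$
correspond to $Z$ and $B$. Decompose forms according to the set $P\subset I$ of
those $k$ for which $x_k$ or $dx_k$ occurs in a monomial. The part of type $P$
survives unchanged on the stratum $\{x_k=0,\ k\in J\}$ if $J\cap P=\emptyset$,
and vanishes otherwise.

Thus the part of type $P$ of our complex is a relative cochain complex, with
constant coefficients, of a pair of posets $(U,U_B)$. Here $U$ consists of the
strata in $Z$ with $J\cap P=\emptyset$, and $U_B$ of those members of $U$ which
lie in $B$. Each poset is empty or has the least element $J=I\setminus P$. So
there is cohomology only if $U\neq\emptyset=U_B$, and then only in degree zero.
This condition says that $P\supset I_B$ and $P\not\supset I_Z$, which describes
$\Omega^p[B]/\Omega^p[B\cup Z]$.
\end{proof}

\begin{say}\label{pairs}
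Apply the same construction to the strata of a simple normal crossing pair
$(X,D)$ proper over $Y$, using the chains with $S_q\not\subset D$. We obtain a
complex $X_\bullet$ whose components are strata. Lemma \ref{strata} with $p=0$
gives
$$
Rf_*\cO_{X_\bullet}\simeq Rf_*\cO_X(-D).
$$
Over $\bC$, the same proof gives
$Rf_*\bC_{X_\bullet}\simeq R(f|_{X\setminus D})_!\bC$. In general, the de Rham
cohomology with compact support of $X\setminus D$ means that of $X_\bullet$.
\end{say}

\begin{say}[Models]\label{models}
Let $X_\bullet\to Y$ be a complex, $\Xi\subset Y$ a closed analytic subset, and
$Y'\to Y$ a finite morphism. Assume that the spaces
$U_n:=(X_n\setminus f^{-1}\Xi)\times_YY'$ are smooth. A \emph{model} for
$(Y',\Xi)$ is a complex $X'_\bullet$ over $Y'$, with $X'_n$ projective over
$X_n$, in which the inverse image of $\Xi$ is a simple normal crossing divisor
with complement $U_\bullet$.

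Models exist over a neighborhood of any compact subspace of $Y$. Given
$X'_{n-1}$, take the closure of $U_n$ in $X_n\times_YY'$, pass to the joint
graph of the face maps to $X'_{n-1}$, and resolve. The relation $\partial^2=0$
persists by density. We can also make a given ideal cosupported in $\Xi$
invertible on $X'_\bullet$. If $Y'=Y$ and $f^{-1}\Xi$ is nowhere dense, passing
to a model does not change $Rf_*\cO$.
\end{say}

\begin{lem}\label{cyclic}
Let $T$ be a simple normal crossing divisor on a manifold $X$. Let $G$ and $A$
be $\bQ$-divisors supported on $T$, and $L$ a line bundle with
$L^N\simeq\cO_X(NG)$. Let $\pi:\widetilde X\to X$ be the associated normalized
cyclic cover. Let $\rho:X'\to X$ be induced by a projective resolution of
$\widetilde X$ which is an isomorphism over $X\setminus T$, such that
$\rho^{-1}T$ is simple normal crossing. Then
$$
R\rho_*\cO_{X'}(\fl{\rho^*A})=\bigoplus_{l=0}^{N-1}L^{-l}(\fl{lG+A}),
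$$
compatibly with the inclusions for varying $A$.
\end{lem}

\begin{proof}
The right hand side is the eigenspace decomposition of
$\pi_*\cO(\fl{\pi^*A})$; compare \cite[\S3]{ev}. By duality it suffices to show
that
$$
R\rho_*\omega_{X'}(-\fl{\rho^*A})=\pi_*\omega_{\widetilde X}(-\fl{\pi^*A}).
$$
The higher direct images are zero by relative Kawamata--Viehweg vanishing,
which holds for projective morphisms in both categories \cite{mu1}. Let $\eta$
be a local generator of $\omega_X(T)$. A section of the right hand side has the
form $u\,\pi^*\eta$ with $\xdiv u\geq\pi^*(A+\varepsilon T)$ for some
$\varepsilon>0$. This inequality pulls back to $X'$, where $\rho^*\eta$ has at
most simple poles. So the section belongs to the left hand side. The other
inclusion is clear.
\end{proof}

\subsection{Surjectivity along a good divisor}

The next two lemmas are versions of the surjectivity that underlies the
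injectivity theorems of Koll\'ar, Esnault--Viehweg and Ambro \cite{ko1,ev,am}.
Here only the divisor $Z$ is compact.

\begin{say}\label{surjsetting}
Let $X_\bullet\to Y$ be a complex, and $\Xi\subset Y$ a closed analytic subset
such that $T:=f^{-1}\Xi$ is a simple normal crossing divisor. Let $\mathfrak a$
be a coherent ideal cosupported in $\Xi$, with
$\mathfrak a\cO_{X_\bullet}=\cO(-Z)$ for a divisor $Z$ with good support. Let
$B$ be an effective divisor supported on $T$ such that $\phi^*B\geq B$ for every
face map $\phi$.
\end{say}

\begin{lem}\label{surj1}
For all $j$ and all $k\geq1$, the map
$$
H^j\bigl(X_\bullet,\Omega^\bullet[kB]/\Omega^\bullet[kB+kZ]\bigr)\to
H^j\bigl(X_\bullet,\cO(-B_\red)/\cO(-(B+Z)_\red)\bigr)
$$
is surjective.
\end{lem}

\begin{proof}
Form the complex $\Gamma_\bullet$ of $(T,Z_\red,B_\red)$ on each $X_n$. A face
map $\phi$ satisfies $\phi^{-1}T=T$, so it sends each open stratum of $T$ into
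an open stratum. It also preserves the supports of $Z$ and $B$. Hence it
induces a map of the complexes $\Gamma_\bullet$, where a chain whose image has
a repetition is sent to zero. This is compatible with composition.

The total complex $V_\bullet$ is a complex of good manifolds. By \eqref{qis}
and Lemma \ref{strata}, our map is
$H^j(V_\bullet,\Omega^\bullet)\to H^j(V_\bullet,\cO)$. Proposition \ref{hodge}
applies.
\end{proof}

\begin{lem}\label{surj2}
Let $L$ be a line bundle on $Y$, let $N\geq2$, and let $s\in H^0(Y,L^N)$ have
its zeros in $\Xi$. Put $G:=\frac1N\xdiv f^*s$ and
$\mathcal G(A):=f^*L^{-1}(\fl{G-A})$. Then, for $k\geq1$ and
$0<\varepsilon\ll1$, the map
$$
H^j\bigl(X_\bullet,\mathcal G(kB)/\mathcal G(kB+kZ)\bigr)\to
H^j\bigl(X_\bullet,\mathcal G(\varepsilon B)/
\mathcal G(\varepsilon B+\varepsilon Z)\bigr)
$$
is surjective.
\end{lem}

\begin{proof}
Let $\rho:X'_\bullet\to X_\bullet$ be a model for $(Y[\sqrt[N]{s}],\Xi)$. Put
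$B':=\rho^*B$ and $Z':=\rho^*Z$. The surjection of Lemma \ref{surj1} on
$X'_\bullet$ factors through the cohomology of the terms of degree zero. Hence
$$
\cO(-kB')/\cO(-kB'-kZ')\to
\cO(\fl{-\varepsilon B'})/\cO(\fl{-\varepsilon B'-\varepsilon Z'})
$$
is surjective on $H^j$. By Lemma \ref{cyclic}, our map is its summand with
$l=1$.
\end{proof}

\subsection{Torsion-freeness}

For a complex over a manifold $Y$ we put
$$
\cN^j:=R^jf_*\cO_{X_\bullet},\qquad
\cM^j:=\mathcal Ext^{-j}(Rf_*\cO_{X_\bullet},\cO_Y).
$$
For the complex of \ref{pairs}, \eqref{duality} gives
$\cM^{d-i}=R^if_*\omega_{X/Y}(D)$. So the following is a form of Koll\'ar's
torsion-free theorem \cite{ko1}. See \cite{tak,ccm} for K\"ahler morphisms, and
\cite{mu1,mu2} for the use of local cohomology in such questions.

\begin{prop}\label{torsionfree}
Let $X_\bullet\to Y$ be a complex over a manifold, with good fiber over $y$. Let
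$g$ be an element of the maximal ideal $\fm$ of $\cO_{Y,y}$ such that
$f^{-1}\{g=0\}$ is nowhere dense. Then $g$ is a non-zero-divisor on every
$\cM^j_y$.
\end{prop}

\begin{proof}
Passing to a model, we may assume that $\fm\cO_{X_\bullet}=\cO(-Z)$ and that
$E:=\xdiv f^*g$ has simple normal crossing support. For a line bundle $\cF$ on
$X_\bullet$, the \v Cech complex on generators of $\fm$ gives
$$
H^{j+1}_\fm((Rf_*\cF)_y)=H^j(X_\bullet,\cF(*Z)/\cF).
$$
By local duality we must show that $g$ acts surjectively on these groups for
$\cF=\cO$. Equivalently, we must show that
$$
\mu:H^j\bigl(\cO(-E)(*Z)/\cO(-E)\bigr)\to H^j\bigl(\cO(*Z)/\cO\bigr)
$$
is surjective.

Let $B$ be the sum of the components of $E$ not contained in $Z$. Face maps
preserve $E\setminus Z$, so $\phi^*B\geq B$. Fix a rational $\delta>0$ with
$\fl{\delta E}=0$, and put $\cF_t:=\cO(\fl{\delta E+tZ})$ for $t\geq0$. These
sheaves increase from $\cF_0=\cO$ to $\cO(*Z)$, and they jump at a discrete set
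of positive rational numbers. We show by induction on the jumps that
$H^j(\cF_t/\cO)$ maps into the image of $\mu$.

Let $t$ be a jump and $\xi\in H^j(\cF_t/\cO)$. Take an integer $m>t$ and general
linear forms $h_1,\dots,h_m$ in coordinates at $y$. Write
$\xdiv f^*h_a=Z+H_a$. The $H_a$ are general members of a free linear system. We
apply Bertini's theorem to the compact strata of $E$ contained in $Z$, and
shrink $Y$. Then $E_\red+\sum H_a$ is a reduced simple normal crossing divisor.
Now use Lemma \ref{surj2} with $L=\cO_Y$ and
$s=g^{N\delta}(h_1\cdots h_m)^{Nt/m}$, for $N$ divisible enough. We have
$$
G=\delta E+tZ+\frac tm\sum H_a,\qquad
\mathcal G(\varepsilon B)=\cF_t,\qquad
\mathcal G(\varepsilon B+\varepsilon Z)=\cF_{t-\varepsilon}.
$$
So, for any $k$, the image of $\xi$ in $H^j(\cF_t/\cF_{t-\varepsilon})$ comes
from a class
$$
\eta\in H^j\bigl(\cF_t(-kB)/\cF_t(-kB-kZ)\bigr).
$$
For large $k$ we have $\cF_t(-kB)\subset\cO(-E)(*Z)$ and
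$\cF_t(-kB-kZ)\subset\cO(-E)$. Thus $\eta$ defines a class
$\bar\eta\in H^j(\cF_t/\cO)$ which maps into the image of $\mu$. The difference
$\xi-\bar\eta$ comes from $H^j(\cF_{t-\varepsilon}/\cO)$, and we conclude by
induction.
\end{proof}

\section{Hodge bundles without polarizations}\label{sec3}

\subsection{Canonical extension}

\begin{say}\label{setting3}
Let $\Sigma$ be a simple normal crossing divisor on a manifold $Y$. Let
$X_\bullet\to Y$ be a complex which is smooth over $Y_0=Y\setminus\Sigma$, with
$f^{-1}\Sigma$ nowhere dense. We may assume $\dim Y>0$, since otherwise
Proposition \ref{hodge} gives everything. Locally on $Y$, pass to a model for
$(Y,\Sigma)$ and put
$$
\cK^j:=R^jf_*\Omega^\bullet_{X_\bullet/Y}(\log),\qquad \cV^j:=(\cK^j)^{**}.
$$
Here $\Omega^\bullet_{X_\bullet/Y}(\log)$ is the quotient of
$\Omega^\bullet(\log f^{-1}\Sigma)$ by the ideal generated by
$f^*\Omega^1_Y(\log\Sigma)$. The sheaf $\cK^j$ is coherent and maps to $\cN^j$.
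On $Y_0$ it carries the Gauss--Manin connection, so there it is locally free
and commutes with base change.
\end{say}

The next lemma is classical over $\bC$ \cite{d1,katz,st}. We give a proof which
also works for rigid spaces.

\begin{lem}\label{extension}
\begin{enumerate}
\item[(i)] The sheaf $\cV^j$ is locally free and independent of the model. Its
connection has log poles along $\Sigma$, and the eigenvalues of the residues
lie in $\bQ\cap[0,1)$.
\item[(ii)] Let $\tau:Y'\to Y$ be a finite morphism from a manifold, and
$\Xi\supset\Sigma$ a closed analytic subset such that $\tau^{-1}\Xi$ is a
simple normal crossing divisor. Define $\cV'^j$ by a model for $(Y',\Xi)$. If
$\cV^j$ is unipotent, then $\cV'^j=\tau^*\cV^j$.
\item[(iii)] If $\tau$ is the cover $z=w^N$, where $z$ defines a component of
$\Sigma$, then $\cV^j=(\tau_*\cV'^j)^{\mu_N}$. For $N$ divisible enough, the
residue of $\cV'^j$ along $\{w=0\}$ is nilpotent.
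\end{enumerate}
\end{lem}

\begin{proof}
\step{1}{Residues}
Remove a closed analytic subset of codimension at least two, so that locally
$\Sigma=\{z=0\}$ is smooth and the strata of $S:=\xdiv f^*z=\sum m_kS_k$ are
smooth over it. Then $\mathcal C:=\Omega^\bullet_{X_\bullet/Y}(\log)$ has
locally free terms, and $\cK^j$ has a logarithmic Gauss--Manin connection.
Moreover, $\cK^j/z\cK^j$ embeds in $R^jf_*(\mathcal C/z\mathcal C)$.

On each $X_n$, filter $\mathcal C/z\mathcal C$ with successive quotients
$\mathcal C(-A)\otimes\cO_{S_k}$, where $0\leq A\leq S-S_k$. Let
$S_k=\{x_k=0\}$ have multiplicity $a$ in $A$. Along $S_k$, the log vector field
$m_k^{-1}x_k\partial_{x_k}$ is globally defined and lifts $z\partial_z$. Its Lie
derivative acts on this quotient by $a/m_k$. Therefore the residue on $\cK^j$,
and hence on $\cV^j$, is annihilated by a polynomial with roots in
$\bQ\cap[0,1)$. By reflexivity, the connection on $\cV^j$ and this property
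extend over the removed subset.

\step{2}{Local freeness}
Choose coordinates $z_1,\dots,z_e$ at $y$ adapted to $\Sigma$. The commuting
operators $z_l\partial_{z_l}$ act on $\fm^k\cV^j/\fm^{k+1}\cV^j$ with joint
eigenvalues in $\beta+[0,1)^e$, where $\beta\in\mathbb Z_{\geq0}^e$ and
$|\beta|=k$. So the completion of $\cV^j_y$ is the product of its joint
generalized eigenspaces. Those with eigenvalues in $[0,1)^e$ span a subspace
$U\simeq\cV^j/\fm\cV^j$.

The map from $U[[z]]$ to the completion is surjective by Nakayama's lemma. It
is injective on each $z^\beta U$ by torsion-freeness, and different $\beta$
give different eigenvalues. Hence it is bijective.

\step{3}{Comparison}
A locally free logarithmic extension with eigenvalues in $[0,1)$ is determined
by the associated meromorphic connection; see \cite[II.5]{d1}. The pull-back
$\tau^*\cK^j\to\cK'^j$ is a map of coherent sheaves which is an isomorphism off
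the divisor. So it identifies the meromorphic connections. Since two models are
dominated by a third, this gives the independence in (i).

In (ii), the residues of $\tau^*\cV^j$ are sums of commuting nilpotent
operators. In (iii), the residue of $(\tau_*\cV'^j)^{\mu_N}$ has eigenvalues in
$[0,1)$. So both equalities follow by uniqueness. Finally, $\tau$ multiplies
the eigenvalues by $N$ modulo $\mathbb Z$.
\end{proof}

We next treat arcs, by the argument of Du Bois and Jarraud \cite{dj}.

\begin{lem}\label{arc}
Assume that the fiber over $y$ is good. Let $\Xi\supset\Sigma\cup\{y\}$ be a
nowhere dense closed analytic subset. After shrinking $Y$, there are a finite
morphism $\gamma:(C,0)\to(Y,y)$ from a disc with coordinate $w$, with
$\gamma^{-1}\Xi=\{0\}$, and a model $X^C_\bullet$ for $(C,\Xi)$, with the
following properties for all $j$.
\begin{enumerate}
\item[(i)] The sheaf $\cN^j_C$ is free, and $\cV^j_C\to\cN^j_C$ is surjective.
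\item[(ii)] We have $\cN^j_C/w\cN^j_C\simeq H^j(X^C_\bullet,\cO_{S_\red})$,
where $S:=\xdiv w$.
\end{enumerate}
We can choose $X^C_\bullet$ to map to any given model for $(Y,\Xi')$ with
$\Xi'\subset\Xi$.
\end{lem}

\begin{proof}
Take a small smooth curve $C_1$ with coordinate $z$ and $C_1\cap\Xi=\{y\}$.
Take a model $X^1_\bullet$ for $(C_1,\Xi)$, starting from the given model if
there is one. Let $N$ be divisible by all multiplicities of $\xdiv z$ on
$X^1_\bullet$. Define $C$ by $z=w^N$, and let $\rho:X^C_\bullet\to X^1_\bullet$
be a model.

The coefficients of $G:=\frac1N\xdiv z$ are inverses of integers, so
$\fl{(l-1)G}=\fl{(l-\varepsilon)G}$ for $l\in\mathbb Z$. As $S=\rho^*G$, Lemma
\ref{cyclic} gives $R\rho_*\cO(-S)=R\rho_*\cO(-S_\red)$. Thus
$H^j(\cO_S)=H^j(\cO_{S_\red})$.

Put $\mathcal C:=\Omega^\bullet_{X^C_\bullet/C}(\log)$. The surjection of Lemma
\ref{surj1} with $Z=S$ and $B=0$ factors through
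$H^j(\mathcal C/w^k\mathcal C)$. So this group surjects onto $H^j(\cO_S)$ for
every $k$. Choose $k$ such that $w^{k-1}$ kills the torsion of $\cK_C^{j+1}$ at
$0$. Then $H^j(\mathcal C/w^k\mathcal C)$ and $\cK^j_{C,0}$ have the same image
in $H^j(\mathcal C/w\mathcal C)$. Hence the composite
$$
\cK^j_{C,0}\to\cN^j_{C,0}\to H^j(\cO_S)
$$
is surjective for all $j$. The long exact sequence of multiplication by $w$
shows that every $\cN^j_{C,0}$ is free, and gives (ii). Nakayama's lemma gives
the rest of (i).
\end{proof}

By \ref{pairs} and \eqref{duality}, the next theorem implies Theorem \ref{A}.
Note that over $Y_0$ the kernel of $\cV^j\to\cN^j$ is the Hodge filtration step
$F^1$, whose annihilator is the bottom step $F^d$ of the dual.

\begin{thm}\label{canext}
In the setting of \ref{setting3}, assume that the fiber over $y$ is good. Then,
near $y$, every $\cN^j$ is locally free and $\cK^j\to\cN^j$ induces a surjection
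$\cV^j\to\cN^j$. In particular, $\cM^j=(\cN^j)^*$ is a subbundle of $(\cV^j)^*$.
\end{thm}

\begin{proof}
\step{1}{Unipotent reduction}
Let $\tau$ be a cover as in Lemma \ref{extension} (iii). By Lemma \ref{cyclic},
$\cN^j$ is the invariant summand of $\tau_*\cN'^j$. Suppose that the theorem
holds on $Y'$. Then $\cN^j$ is locally free, and $\cV^j\to\cN^j$ is the
invariant part of a surjection. So we may assume that all $\cV^j$ are
unipotent.

\step{2}{Testing on an arc}
Consider the natural maps
$$
\varphi^j:\cM^j\to(\cN^j)^*\to(\cK^j)^*=(\cV^j)^*.
$$
We prove by ascending induction on $j$ that $\varphi^j$ is an isomorphism onto
a subbundle near $y$. For $j\ll0$ both sides vanish.

Apply Lemma \ref{arc} with a set $\Xi$ outside which all $\cN^j$ are locally
free. The pull-back
$L\gamma^*Rf_*\cO_{X_\bullet}\to Rf_*\cO_{X^C_\bullet}$ is an isomorphism on
$C\setminus\{0\}$. We dualize it and take cohomology in degree $-j$. The
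sheaves $\cM^{j'}$ with $j'<j$, which sit in higher degrees, are free by
induction. Hence no Tor terms intervene, and we obtain a map
$(\cN^j_C)^*\to\gamma^*\cM^j$. By Lemma \ref{extension} (ii) we can form the
composite
$$
(\cN_C^j)^*\longrightarrow\gamma^*\cM^j
\xrightarrow{\ \gamma^*\varphi^j\ }\gamma^*(\cV^j)^*=(\cV_C^j)^*.
$$
It agrees with the dual of $\cV^j_C\to\cN^j_C$ on $C\setminus\{0\}$, hence on
$C$. By Lemma \ref{arc} (i) it has rank $r$ at $0$, where $r$ is the rank of
$\cN^j_C$. This is also the generic rank of $\cM^j$.

So there are $r$ sections of $\cM^j$ near $y$ whose images form a basis of a
subbundle $\mathcal E\subset(\cV^j)^*$. The composite
$\cM^j\to(\cV^j)^*/\mathcal E$ vanishes generically, hence everywhere. Thus
$\varphi^j$ maps $\cM^j$ onto $\mathcal E$, with torsion kernel. This kernel is
zero at $y$ by Proposition \ref{torsionfree}, which applies to every non-zero
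$g\in\fm$. This completes the induction.

Since all $\cM^j$ are locally free, biduality gives $\cN^j=(\cM^j)^*$. The dual
of $\varphi^j$ is the required surjection.
\end{proof}

\begin{cor}\label{fiber}
Assume in addition that $\cV^j$ is unipotent for one given $j$. Let $X'_\bullet$
be a model for $(Y,\Xi')$ with $\Xi'$ nowhere dense, and let $F$ be its reduced
fiber over $y$. Then $\cN^j/\fm\cN^j\to H^j(X'_\bullet,\cO_F)$ is injective.
\end{cor}

\begin{proof}
Take an arc as in Lemma \ref{arc} with $X^C_\bullet$ mapping to $X'_\bullet$.
Since $\gamma^*\cV^j=\cV^j_C$ surjects onto $\cN^j_C$, so does $\gamma^*\cN^j$.
These two sheaves are free of the same rank, so $\gamma^*\cN^j=\cN^j_C$. By
Lemma \ref{arc} (ii), the composite
$\cN^j/\fm\cN^j\to H^j(\cO_F)\to H^j(\cO_{S_\red})$ is bijective.
\end{proof}

\subsection{Semi-positivity theorem}

A vector bundle on a projective variety is semi-positive if and only if no
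pull-back of it to a smooth projective curve has a quotient line bundle of
negative degree. Hence Theorem \ref{B} follows from Theorem \ref{canext} and the
next statement. The curve is allowed to map into $\Sigma$. The idea of deriving
positivity from injectivity and vanishing theorems goes back to Koll\'ar
\cite{ko1}.

\begin{thm}\label{semi}
In the setting of \ref{setting3}, assume that $\cV^j$ is unipotent. Let
$\nu:V\to Y$ be a morphism from a smooth connected projective curve such that
$X_\bullet\times_YV$ is good. Then $H^0(V,\nu^*\cN^j\otimes A^{-1})=0$ for
every ample line bundle $A$ on $V$.
\end{thm}

\begin{proof}
Replace $X_\bullet\to Y$ by its product with $V$, and $\nu$ by its graph. Then
$V$ is a nowhere dense closed submanifold of $Y$, with a retraction $p:Y\to V$.
Shrink $Y$ around $V$. Take a model $X'_\bullet$ for $(Y,V)$ on which the ideal
of $V$ becomes $\cO(-Z)$. The support of $Z$ is good. Put
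$$
\mathcal Q:=R^jf_*\cO_{Z_\red},
$$
a coherent sheaf on $V$. For every $v\in V$, the injection of Corollary
\ref{fiber} factors through the fiber of $\mathcal Q$ at $v$. Therefore the
locally free sheaf $\cN^j|_V$ embeds in $\mathcal Q$. It suffices to show that
every $\sigma\in H^0(V,\mathcal Q\otimes A^{-1})$ is a torsion section.

Take $N\gg0$ and a general section $s$ of $A^N$. Its zeros are simple, and they
are regular values on all strata of $Z$. After shrinking $Y$, the divisor
$H:=\xdiv f^*p^*s$ is smooth and $Z_\red+H$ is reduced and simple normal
crossing. Apply Lemma \ref{surj2} with $L=p^*A$, $G=\frac1NH$ and $B=H$. The
resulting surjection factors through
$$
s^k:H^j(X'_\bullet,\cO_{Z_\red}\otimes A^{-1-kN})\to
H^j(X'_\bullet,\cO_{Z_\red}\otimes A^{-1}),
$$
so this map is surjective for every $k$. Since $V$ is a curve, the Leray
spectral sequence shows that the target surjects onto
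$H^0(V,\mathcal Q\otimes A^{-1})$. Thus
$\sigma\in s^kH^0(V,\mathcal Q\otimes A^{-1-kN})$ for every $k$. For large $k$
this space consists of torsion sections.
\end{proof}

\section{Kawamata's positivity theorem for proper morphisms}\label{sec4}

\subsection{Positivity theorem}

\begin{thm}\label{kpt}
Let $f:X\to Y$ be a proper surjective morphism with connected fibers between
connected manifolds. Let $P=\sum P_a$ and $\Sigma=\sum\Sigma_l$ be simple normal
crossing divisors on $X$ and $Y$ with $f^{-1}\Sigma\subset P$. Let
$\Delta=\sum d_aP_a$ be a $\bQ$-divisor, not necessarily effective, and put
$\Delta^{<1}:=\sum_{d_a<1}d_aP_a$. Assume the following.
\begin{enumerate}
\item[(1)] $X$ and the strata of $P$ are smooth over $Y\setminus\Sigma$.
\item[(2)] $d_a\leq1$ whenever $f(P_a)=Y$.
\item[(3)] $f_*\cO_X(\lceil-\Delta^{<1}\rceil)$ has rank one.
\item[(4)] $K_X+\Delta\sim_\bQ f^*(K_Y+L)$ for a $\bQ$-line bundle $L$.
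\end{enumerate}
Let $\gamma_l$ be the log canonical threshold of $f^*\Sigma_l$ for $(X,\Delta)$
over general points of $\Sigma_l$. Put $M:=L-\sum(1-\gamma_l)\Sigma_l$. Then
$\deg\nu^*M\geq0$ for every morphism $\nu:V\to Y$ from a smooth connected
projective curve such that $X\times_YV$ is good.
\end{thm}

We follow the cyclic cover argument of \cite{ka2,f1}. Kawamata's covering trick
is not available on $Y$, and we use the following lemma instead.

\begin{lem}\label{root}
Let $V\subset Y$ be a smooth connected projective curve and $L$ a line bundle
on $Y$ with $N\mid\deg L|_V$. Then $L$ has an $N$-th root on a neighborhood of
$V$.
\end{lem}

\begin{proof}
The restriction $L|_V$ has an $N$-th root. On a finite covering of $V$ by small
open subsets of $Y$, lift its transition functions to units $g_{ab}$. We can
choose transition functions $l_{ab}$ of $L$ such that
$u_{ab}:=l_{ab}g_{ab}^{-N}$ equals $1$ on $V$. After shrinking, $u_{ab}$ is so
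close to $1$ that the binomial series defines $u_{ab}^{1/N}$. The coboundary of
$g_{ab}u_{ab}^{1/N}$ is an $N$-th root of unity close to $1$, so it equals $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kpt}]
\step{1}{Reductions}
Replace $\Delta$ by $\Delta-\sum(1-\gamma_l)f^*\Sigma_l$. Then $L=M$, and we
have the following property.
\begin{itemize}
\item[$(*)$] For each $l$, the largest coefficient in $\Delta+f^*\Sigma$ of a
prime divisor mapping onto $\Sigma_l$ is $1$.
\end{itemize}
We may replace $V$ by a finite cover, and then $Y$ by a neighborhood of the
graph of $\nu$ in $Y\times V$. By Lemma \ref{root}, finitely many given line
bundles on $Y$ acquire roots of any given order in this way. So we may assume
that $M$ is a line bundle and that, for some $r\geq2$,
$$
\mathcal L^r\simeq\cO_X(r\Delta),\qquad
\mathcal L:=f^*M\otimes\omega_{X/Y}^{-1}.
$$

In the same way, for any $N$ we can form the smooth cover $\tau:Y'\to Y$ which
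extracts $N$-th roots of all the $\Sigma_l$. A finite cover of $V$ lifts to
$Y'$. Let $g:X'\to X$ be a resolution of the base change, unchanged over
$Y\setminus\Sigma$, with $g^{-1}P$ simple normal crossing. Put
$\Sigma':=\tau^{-1}\Sigma$, and define $\Delta'$ by
$$
K_{X'}+\Delta'+f'^*\Sigma'=g^*(K_X+\Delta+f^*\Sigma).
$$
Since $K_{Y'}+\Sigma'=\tau^*(K_Y+\Sigma)$, conditions (1)--(4) hold with
$\tau^*M$ in place of $L$. The ramification formula shows that $(*)$ is
preserved; see \cite[Proposition 5.20]{km}. So we may also replace $Y$ by $Y'$.

\step{2}{The cyclic cover}
Let $E$ be the sum of the $P_a$ with $f(P_a)=Y$ and $d_a=1$. Let $\rho:W\to X$
be the functorial resolution of the normalized cyclic cover defined by
$\mathcal L^r\simeq\cO_X(r\Delta)$. Put $F:=\rho^*E$ and $h:=f\circ\rho$.

Locally the cover is a product with a smooth factor whose coordinates include
the equations of $E$. Over $Y\setminus\Sigma$ they also include the coordinates
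of $Y$. By functoriality the same holds for $W$. Hence $h:(W,F)\to Y$ satisfies
\ref{setting}. The construction commutes with the cover $\tau$ up to a
bimeromorphic map which is an isomorphism over $Y\setminus\Sigma$. By Lemma
\ref{extension} (iii) we may thus assume that the bundles $\cV^j$ of $(W,F)$ are
unipotent.

By Theorems \ref{A} and \ref{B}, $h_*\omega_{W/Y}(F)$ is locally free near
$\nu(V)$, and its pull-back to $V$ is semi-positive. We have
$$
\rho_*\omega_{W/Y}(F)=\bigoplus_{k=0}^{r-1}
\omega_{X/Y}\otimes\mathcal L^k(E-\fl{k\Delta}).
$$
The term $k=1$ gives the direct summand $M\otimes f_*\cO_X(E-\fl\Delta)$ of
$h_*\omega_{W/Y}(F)$.

\step{3}{The summand is $M$}
The horizontal part of $E-\fl\Delta$ is that of $\lceil-\Delta^{<1}\rceil$,
which is effective. So $f_*\cO_X(E-\fl\Delta)$ has rank one by (3).

Let $P_a$ map onto $\Sigma_l$ and have multiplicity $w_a$ in $f^*\Sigma_l$. By
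$(*)$ we have $-\fl{d_a}\geq w_a-1$, with equality for at least one such $a$.
Hence $f_*\cO_X(E-\fl\Delta)=\cO_Y$ outside a subset of codimension two. Near
$\nu(V)$ this sheaf is invertible, so it is trivial there. Thus $\nu^*M$ is a
direct summand of a semi-positive bundle.
\end{proof}

\subsection{Application}

\begin{proof}[Proof of Theorem \ref{C}]
The ring is a domain, so it suffices to treat a truncation of it. We may assume
that $K_X+\Delta\sim_\bQ G$ with $G$ effective, and consider
$\bigoplus H^0(X,mG)$ for divisible $m$. Let $\kappa$ be the largest dimension
of the images of the maps defined by the $|mG|$. The case $\kappa=0$ is clear,
so assume $\kappa>0$.

Call the given space $X^\circ$. We may pass to a higher log resolution. We then
replace $\Delta$ by the positive part of its crepant pull-back, and add the
negative part to the pull-back of $G$. The spaces $H^0(X,mG)$ do not change,
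even if we allow further poles along divisors exceptional over $X^\circ$.

\step{1}{The Iitaka fibration}
By Stein factorization, GAGA and resolution, we obtain $f:X\to Y$ with connected
fibers, where $Y$ is a smooth projective variety of dimension $\kappa$.
Moreover, $G\geq f^*H$ for an effective big $\bQ$-divisor $H$.

The sheaves $f_*\cO_X(mG)$ have rank one. Otherwise, twisting by a large
multiple of $H$ would give a section of a multiple of $G$ which is non-constant
on general fibers, contrary to the maximality of $\kappa$. So all sections of
$mG$ are rational functions on $Y$.

Only finitely many prime divisors $\Gamma$ of $X^\circ$ have image of
codimension at least two in $Y$. Blowing up such an image and resolving
strictly lowers the vanishing order of $f^*\omega_Y\to\Omega^\kappa_X$ along
$\Gamma$. After finitely many steps there is no such $\Gamma$. After further
blow-ups there are $\Sigma$ and $P\supset\operatorname{Supp}(\Delta+G)$
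satisfying (1) of Theorem \ref{kpt}.

\step{2}{Descent to $Y$}
Let $A$ be the largest $\bQ$-divisor on $Y$ such that $G\geq f^*A$ over the
complement of a subset of codimension two. Then $A\geq H$, so $A$ is big. The
negative part of $G-f^*A$ is exceptional over $X^\circ$. Hence
$H^0(X,mG)=H^0(Y,mA)$ for divisible $m$.

We apply Theorem \ref{kpt} to $\Delta':=\Delta-G+f^*A$, with $L=A-K_Y$.
Condition (3) holds because $0\leq\lceil-\Delta'\rceil\leq\lceil G\rceil$ on
general fibers. For each $l$, the coefficients in $\Delta'$ of the divisors
mapping onto $\Sigma_l$ are less than $1$. One of them is non-negative, by the
maximality of $A$. Thus $0<\gamma_l\leq1$, and
$$
A\sim_\bQ K_Y+\Theta+M
$$
with $(Y,\Theta)$ klt and $M$ nef.

Write $A\sim_\bQ A_1+A_2$ with $A_1$ ample and $A_2$ effective. For small
rational $\varepsilon>0$, the pair $(Y,\Theta+\varepsilon A_2)$ is klt and
$M+\varepsilon A_1$ is ample. So $(1+\varepsilon)A\sim_\bQ K_Y+\Theta'$ for a
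projective klt pair $(Y,\Theta')$. Its log canonical ring is finitely generated
by \cite[Corollary 1.1.2]{bchm}.
\end{proof}

\section{Examples}\label{sec5}

In this section $K=\bC$ and $D=0$.

\begin{ex}[A good fiber with non-K\"ahler neighbors]
Clemens and Friedman constructed smoothings of nodal Moishezon threefolds whose
smooth fibers have $b_2=0$ \cite{fr}. These smooth fibers are not in class
$\mathcal C$. After resolving the total space, Theorem \ref{A} applies at the
origin. Over no neighborhood of the origin is the family bimeromorphic to a
K\"ahler morphism.
\end{ex}

\begin{ex}[Good fibers do not suffice for Theorem \ref{B}]\label{twistor}
There is a smooth family $g:T\to\mathbb P^1$ of two-dimensional complex tori
with $T=(\cO(1)\oplus\cO(1))/\mathbb Z^4$ \cite{atiyah}. It satisfies
$\omega_{T/\mathbb P^1}=g^*\cO(-2)$. So the conclusions of Theorems \ref{B} and
\ref{kpt} fail, although every fiber is K\"ahler.

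Even local projectivity is not enough for Theorem \ref{B}. Let $\mathbb V$ be
the first integral cohomology of a non-isotrivial abelian scheme over a
projective curve $V$. Fix an elliptic curve $E$, and let
$f:X=E\otimes_{\mathbb Z}\mathbb V^*\to V$ be the associated locally trivial
bundle of abelian varieties. Then $R^1f_*\cO_X\simeq\mathbb V\otimes\cO_V$
contains the Hodge bundle of the abelian scheme, which has positive degree.
Hence its dual $R^{d-1}f_*\omega_{X/V}$ is not semi-positive.
\end{ex}

\begin{ex}[The fiber over $y$ matters in Theorem \ref{A}]
Let $\pi:W\to\bC^2$ be the blow-up of the origin, with projection
$q:W\to\mathbb P^1$. Let $h:X\to W$ be the pull-back of the family $T$ of
Example \ref{twistor}, and put $f:=\pi\circ h$. Outside the origin $f$ is smooth
with K\"ahler fibers. We have $h_*\omega_X=q^*\cO(-3)$, so
$R^1\pi_*h_*\omega_X$ is a non-zero sheaf supported at the origin. It embeds in
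$R^1f_*\omega_X$ by the Leray spectral sequence. Thus $R^1f_*\omega_X$ is not
locally free.
\end{ex}

\section{Appendix: Proposition \ref{hodge} for rigid spaces}\label{sec6}

We first prove the proposition over complete discretely valued fields of
characteristic zero with algebraically closed residue field $k$. We then pass
to $K$. Formal models of $V_\bullet$ are constructed by induction on $n$, as in
\ref{models}, so that all face maps extend. They are proper because the $V_n$
are.

\step{1}{Discrete valuation, $\operatorname{char}k=p>0$}
For a smooth proper rigid space, Scholze \cite[Theorems 7.11, 8.4]{scholze}
identifies $p$-adic \'etale cohomology with de Rham cohomology after tensoring
with $B_{\mathrm{dR}}$, and with Hodge cohomology after passing to the
associated graded. The identification is induced by functorial filtered
quasi-isomorphisms of complexes. So it passes to the total complexes of
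$V_\bullet$, and we obtain
$$
\dim H^j(V_\bullet,\Omega^\bullet)
=\dim H^j_{\text{\'et}}(\overline V_\bullet,\bQ_p)
=\sum_q\dim H^{j-q}(V_\bullet,\Omega^q).
$$
Thus the Hodge spectral sequence degenerates, and the surjectivity follows.

\step{2}{The field $k((t))$, $\operatorname{char}k=0$}
Choose regular formal models with simple normal crossing special fibers
\cite{temkin}. Adjoin $w=t^{1/N}$, with $N$ divisible by all multiplicities, and
normalize. We get flat models $\mathfrak V_\bullet$ over $k[[w]]$. Their special
fibers $S_\bullet$ are reduced and formally locally boundaries of toric
varieties. So they have Du Bois singularities.

Let $\mathcal C$ be the continuous de Rham complex of $\mathfrak V_\bullet$ over
$k[[w]]$. We claim that
$$
H^j(\mathcal C/w^m\mathcal C)\to H^j(S_\bullet,\cO)
$$
is surjective for every $m$. This is a statement about finitely many proper
$k$-schemes, so we may assume $k=\bC$ and use GAGA. The constant sheaf $\bC$
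then maps to $\mathcal C/w^m\mathcal C$. The composite
$H^j(S_\bullet,\bC)\to H^j(S_\bullet,\cO)$ is surjective, because
$R\Gamma(S_\bullet,\bC)$ underlies a mixed Hodge complex with
$\operatorname{Gr}^0_F=R\Gamma(S_\bullet,\cO)$ \cite{d2,db}. This proves the
claim.

The groups $H^j(\mathcal C/w^m\mathcal C)$ are finite-dimensional. Passing to
the limit, we see that $H^j(\mathcal C)\to H^j(S_\bullet,\cO)$ is surjective.
The quotient $H^j(\mathfrak V_\bullet,\cO)/w$ embeds in $H^j(S_\bullet,\cO)$.
So $H^j(\mathcal C)\to H^j(\mathfrak V_\bullet,\cO)$ is surjective by
Nakayama's lemma. It remains to invert $w$.

\step{3}{The general case}
We use the spreading out argument of Conrad and Gabber, as given for one space
in \cite[Proposition 13.15, Corollary 13.16]{bms}. Let $k$ be the residue field
of $K$. Choose a complete discrete valuation ring $\Lambda\subset\cO_K$ with
residue field $k$ and uniformizer $\varpi$, namely the Witt vectors or
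$k[[\varpi]]$. Take flat formal models $\mathfrak V_\bullet$ over $\cO_K$.

Their special fibers, with the face maps and the relations among their
composites, form a finite diagram of proper $k$-schemes. Its functor of flat
deformations over $\Lambda$ satisfies Schlessinger's conditions, so it has a
hull $R$. Each surjection $\cO_K/\varpi^{m+1}\to\cO_K/\varpi^m$ is a filtered
union of surjections of Artinian local $\Lambda$-algebras. By finite
presentation and versality, $\mathfrak V_\bullet$ is therefore induced by a
continuous map $R\to\cO_K$.

If $x_1,\dots,x_e$ generate the maximal ideal of $R$, this map factors through
the $\varpi$-adic completion of $R[x_1^m/\varpi,\dots,x_e^m/\varpi]$ for large
$m$. Hence $V_\bullet$ is the base change of a complex of proper flat spaces
over an affinoid $\Lambda[1/\varpi]$-algebra $A$, along a continuous map
$A\to K$. Dividing by the kernel, we may assume that $A\subset K$.

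The image of the non-smooth locus is then a proper Zariski closed subset. So we
can pass to an affinoid subdomain containing our $K$-point, over which the
family is smooth and its Hodge and de Rham cohomology sheaves are locally free.
These sheaves commute with base change. By Steps 1 and 2, the map
$R^jf_*\Omega^\bullet\to R^jf_*\cO$ is surjective at every classical point. It
is therefore surjective, and so is its base change to $K$. \qed

\end{document}
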